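\documentclass[a4paper,10pt]{article}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\setlist[enumerate,1]{label=(\alph*)}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{para}[theorem]{}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbf{R}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\HM}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\cs}{cs}
\DeclareMathOperator{\ct}{ct}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\title{Tubes are the only obstruction\\ to Alexandrov's sphere theorem\\
for degenerate elliptic curvature equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

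\begin{document}
\maketitle

\begin{abstract}
Let $f$ be a symmetric $C^1$ function of $n$ variables which is nondecreasing
in each variable and has $0$ as a regular value. We consider closed embedded
$C^2$ hypersurfaces of Euclidean space, hyperbolic space or an open hemisphere
whose principal curvatures satisfy $f=0$. We prove that all of them are geodesic
spheres if and only if no standard torus $\mathbb S^d\times\mathbb S^{n-d}$
satisfies the equation. For $n=2$ we also prove that every solution is a sphere
or a tube of constant radius around a closed curve.
\end{abstract}

\section{Introduction}

Alexandrov's theorem (cf.\ \cite{Ale58}, \cite{Ale62}) characterizes spheres by
a relation among their principal curvatures. Let $\Sigma$ be a compact connected
embedded hypersurface of $\R^{n+1}$, of hyperbolic space or of an open
hemisphere, and suppose that
\begin{equation}\label{eq}
 f(\kappa_1,\dots,\kappa_n)=0\quad\text{on $\Sigma$.}
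\end{equation}
If all the partial derivatives $f_i$ of $f$ are positive, then $\Sigma$ is a
geodesic sphere. The proof by moving planes uses this ellipticity twice: in the
strong maximum principle, when the reflected hypersurface touches $\Sigma$ away
from the plane, and in Hopf's boundary lemma, when the plane meets $\Sigma$
orthogonally.

For the higher order mean curvatures ellipticity is automatic \cite{Kor}, and
there are also proofs by integral formulas \cite{Ros}, \cite{MR}. Santilli and
Valentini \cite{SV} treat these curvature functions on $W^{2,n}$ domains under a
degenerate ellipticity condition. For general relations, ellipticity has been
relaxed in $\R^3$ at the price of a global hypothesis. Chern \cite{Chern} proved
that a \emph{convex} surface of positive curvature is round if one principal
curvature is a decreasing function of the other. For surfaces of \emph{genus
zero}, G\'alvez, Mira and Tassi \cite{GM}, \cite{GMT} need a hypothesis only near
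the umbilics. Neither result covers, for example, the equation
$\kappa_1^3+\kappa_2^3=1$ in positive genus. Its ellipticity fails wherever a
principal curvature vanishes, and this happens on every closed surface of
positive genus.

One cannot simply replace $f_i>0$ by $f_i\ge0$ in Alexandrov's theorem. A thin
tube around a closed curve has constant largest principal curvature, so it
solves equations that do not see the smallest one. This leads to the following
problem.
\begin{equation}\tag{DE}\label{DE}
\parbox{0.82\textwidth}{\it For which degenerate elliptic equations \eqref{eq}
are geodesic spheres the only closed embedded solutions?}
\end{equation}

We solve \eqref{DE} for all regular $C^1$ equations, in every dimension and in
the three ambient spaces. More precisely, let $n\ge2$ and let
$\Gamma\subseteq\R^n$ be an open symmetric set which contains the box
$[s,t]=\prod_i[s_i,t_i]$ whenever $s,t\in\Gamma$ and $s_i\le t_i$ for all $i$.
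Examples are $\R^n$ and the G{\aa}rding cones. We assume that
\begin{equation}\label{hyp}
 f\in C^1(\Gamma)\ \text{is symmetric},\qquad f_1,\dots,f_n\ge0\ \text{on $\Gamma$},
 \qquad \nabla f\neq0\ \text{on $\{f=0\}$.}
\end{equation}
There is no concavity or homogeneity assumption, and $f$ may be independent of
some of its variables on open sets. A \emph{standard torus} is an embedded tube
of constant radius around a round $d$-sphere, $1\le d\le n-1$; cf.\ \ref{tori}.

\begin{theorem}[cf.\ Theorems \ref{main} and \ref{surfaces}]
Suppose $f$ satisfies \eqref{hyp}, and let the ambient space be $\R^{n+1}$,
hyperbolic space or an open hemisphere. Then \eqref{eq} has a compact connected
embedded $C^2$ solution other than a geodesic sphere if and only if it is
satisfied by a standard torus.

If $n=2$, every such solution is a tube of constant radius around a closed curve.
\end{theorem}

Thus Alexandrov's conclusion holds under \eqref{hyp} whenever $f$ is strictly
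increasing, and whenever $f$ is real analytic on $\R^n$. In $\R^{n+1}$ it also
suffices to have ellipticity on the round cylinders that solve the equation;
cf.\ Corollary \ref{cor}. The statement for $n=2$ has the same conclusion as the
theorem of Shiohama and Takagi \cite{ST} on closed surfaces with one constant
principal curvature. The last condition in \eqref{hyp} cannot be dropped, even
at a single point; cf.\ Remark \ref{dumbbell}.

For the proof we fix a point $p$ and maximize the distance from $p$ to the
perpendicular bisector of two points, one on each side of $\Sigma$. This runs
Alexandrov's reflection in all directions at once, in the form of a two-point
maximum principle as in \cite{IL}, \cite{And}, \cite{Bre}. At a maximum a sphere
of some radius $r$ is tangent to $\Sigma$ at both points. Since the direction of
the plane is optimized too, the comparison between the curvatures at the two
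points is \emph{strict}, except for those curvatures that equal the curvature of
this sphere. The equation must then be elliptic in the exceptional directions,
and the contact propagates along them, in the spirit of Bony's maximum principle
\cite{Bony}. A logarithmic penalization takes the place of Hopf's boundary lemma.
Finally we let $p$ vary. Only countably many radii $r$ can occur, and a dimension
count on the parallel sets at these distances shows that, for almost every $p$,
some maximizing pair spans a double normal through $p$. The curvatures at the
ends of these double normals produce the torus.

\section{Preliminaries}

\subsection*{Basic background}

\begin{para}\label{models}
Let $K\in\{0,1,-1\}$. Let $\E$ be, respectively, Euclidean $\R^{n+1}$, Euclidean
$\R^{n+2}$ or Minkowski space $\R^{n+1,1}$, and write $|v|^2=\ip vv$. The space
form $\M$ of curvature $K$ is $\E$ if $K=0$, and a connected component of
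$\{|x|^2=K\}$ otherwise. Bounds on vectors and Hausdorff measures refer to an
auxiliary Euclidean norm on $\E$. In the three cases we set
\[
 (\sn t,\cs t)=(t,1),\quad(\sin t,\cos t),\quad(\sinh t,\cosh t),
\]
and $\ct=\cs/\sn$. Then $\cs^2+K\sn^2=1$. For $x,y\in\M$ we have
$|x-y|=2\sn(\frac12\dist(x,y))$ and, if $K\ne0$, $K\ip xy=\cs(\dist(x,y))$.
We put $r_K=\pi/2$ if $K=1$ and $r_K=\infty$ otherwise.

A \emph{closed hypersurface} is a compact connected embedded $C^2$ hypersurface
$\Sigma\subseteq\M$ without boundary, contained in an open hemisphere if $K=1$.
It bounds a bounded open set $\Omega$, which for $K=1$ we take in the same
hemisphere. We denote by $\nu$ the exterior unit normal and by $A_x=D\nu(x)$ the
shape operator on $T_x\Sigma$. If a curve in $\Sigma$ has velocity $u$ at $x$,
then the part of its acceleration in $\E$ orthogonal to $T_x\Sigma$ is
\begin{equation}\label{acc}
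 -\ip{A_xu}{u}\,\nu(x)-K|u|^2x .
\end{equation}
\end{para}

\begin{para}\label{parallel}
For $r\in\R$ and $x\in\Sigma$ we define
\[
 \phi_r(x)=\cs(r)\,x-\sn(r)\,\nu(x),\qquad \psi_r(x)=K\sn(r)\,x+\cs(r)\,\nu(x).
\]
Thus $r\mapsto\phi_r(x)$ is the inward normal geodesic, with velocity
$-\psi_r(x)$. We have
\[
 \phi_{r+t}=\cs(t)\,\phi_r-\sn(t)\,\psi_r,\qquad
 T_x\Sigma=T_{\phi_r(x)}\M\cap\psi_r(x)^\perp ,
\]
and the differentials are the following endomorphisms of $T_x\Sigma$:
\begin{equation}\label{diff}
 D\phi_r=\cs(r)-\sn(r)A_x,\qquad D\psi_r=K\sn(r)+\cs(r)A_x .
\end{equation}
For $0<r<r_K$ and $t\neq\ct r$ we set
\begin{equation}\label{theta}
 \Theta_r(t)=\frac{K\sn r+t\cs r}{\cs r-t\sn r},\qquad\text{so that}\qquad
 (\cs r-t\sn r)\bigl(\cs r+\Theta_r(t)\sn r\bigr)=1 .
\end{equation}
The function $\Theta_r$ is injective, has positive derivative, and omits the
value $-\ct r$.
\end{para}

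\begin{para}\label{tori}
Suppose
\begin{equation}\label{range}
 1\le d\le n-1,\qquad 0<r<\rho,\qquad r+\rho<r_K .
\end{equation}
Take a geodesic sphere of radius $\rho$ in a totally geodesic
$(d+1)$-dimensional submanifold of $\M$. The points of $\M$ at distance $r$ from
it form a closed hypersurface diffeomorphic to $\mathbb S^d\times\mathbb S^{n-d}$,
which we call a \emph{standard torus}. By \eqref{diff}, at each of its points
$n-d$ principal curvatures equal $\ct r$, and the other $d$ have a common value
$t$ with $|\Theta_r(t)|\le\ct\rho$. That is, $t$ belongs to
\[
 J(\rho,r)=\Theta_r^{-1}\bigl([-\ct\rho,\ct\rho]\bigr)
 =\bigl[-\ct(\rho-r),\ \ct(\rho+r)\bigr].
\]
This interval contains $0$ in its interior.
\end{para}

\subsection*{Curvature functions}

\begin{para}\label{F}
From now on $f$ satisfies \eqref{hyp}. A \emph{closed solution} is a closed
hypersurface whose principal curvatures lie in $\Gamma$ and satisfy \eqref{eq}.
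For a self-adjoint operator $A$ with eigenvalues $\kappa\in\Gamma$ we put
$F(A)=f(\kappa)$. It is known (cf.\ \cite{Lewis}) that $F$ is of class $C^1$ and
\[
 DF(A)=\textstyle\sum_i f_i(\kappa)\,v_i\otimes v_i\ge0
\]
for any corresponding orthonormal eigenbasis $v_1,\dots,v_n$. By symmetry,
\begin{equation}\label{sym}
 f_i(\kappa)=f_j(\kappa)\quad\text{whenever $\kappa_i=\kappa_j$.}
\end{equation}
\end{para}

\begin{lemma}\label{box}
Suppose $0\le d\le n$, $k\in\R$, $s,t\in\R^d$, $s_i<t_i$ for $i\le d$, and
\[
 f(s,k,\dots,k)=f(t,k,\dots,k)=0 .
\]
Then $d\le n-1$, $k\notin[s_i,t_i]$ for $i\le d$, and on
$[s,t]\times\{k\}^{n-d}$ we have
\[
 f=0,\qquad f_1=\dots=f_d=0,\qquad f_{d+1}=\dots=f_n>0 .
\]
Moreover, such $d,s,t$ exist for at most countably many $k$.
\end{lemma}

\begin{proof}
By monotonicity $f$ vanishes on the box, hence so do $f_1,\dots,f_d$. Since
$\nabla f\ne0$, we get $d<n$ and, by \eqref{sym}, $f_{d+1}=\dots=f_n>0$. If
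$k\in[s_i,t_i]$, then \eqref{sym} gives $f_i=f_n$ at some point of the box, which
is impossible. Finally, for a rational $q\in[s,t]$ the number $k$ is a simple
zero of $k'\mapsto f(q,k',\dots,k')$, and simple zeros are isolated.
\end{proof}

We denote by $\mathcal R$ the countable set of radii $r\in(0,r_K)$ such that
$k=\ct r$ occurs in Lemma \ref{box}.

\section{Extremal pairs}\label{sec:pairs}

In this section $\Sigma=\partial\Omega$ is a closed solution which is not a
geodesic sphere.

\begin{para}\label{setup}
Let $U=\M$ if $K\le0$, and let $U=\{p\in\M:\ip px>0\text{ for all }
x\in\overline\Omega\}$ if $K=1$. This is a nonempty open set. We fix $p\in U$. On
\[
 \mathcal D=\{(x,y)\in\overline\Omega\times(\M\setminus\Omega):x\ne y\}
\]
we define
\[
 \ell=|x-y|,\qquad e=\frac{x-y}{\ell},\qquad
 \zeta(x,y)=\frac{|x-p|^2-|y-p|^2}{2\ell},\qquad Z=\sup_{\mathcal D}\zeta .
\]
If $K\neq0$, then $\zeta=-\ip pe$ and $\ip ex=-\ip ey=\ell/2$. We have $Z>0$,
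because the distance from $p$ is not constant on $\Sigma$. If $\zeta(x,y)>0$,
then $y$ is closer to $p$ than $x$ is. Such pairs lie in a fixed compact ball, on
which $|\cdot-p|^2$ is Lipschitz, so $Z<\infty$. We call $(x,y)\in\mathcal D$ an
\emph{extremal pair} for $p$ if $\zeta(x,y)=Z$.
\end{para}

\begin{lemma}\label{optimality}
Suppose $\eps\ge0$, $(x,y)$ maximizes $\zeta+\eps\log\ell$ on $\mathcal D$, and
$z=\zeta(x,y)>0$. Define
\begin{gather*}
 c=p+(z-\eps)e,\qquad \alpha=1-K\ip{x-c}{x},\qquad \beta=1-K\ip{y-c}{y},\\
 a=|\alpha x-c|,\qquad b=|\beta y-c| .
\end{gather*}
Then the following statements hold.
\begin{enumerate}
\item $\beta-\alpha=K\eps\ell$, $\ a^2-b^2=(\alpha+\beta)\eps\ell$, and
$\alpha+\beta\ge\alpha_0$, where $\alpha_0>0$ depends only on $p$ and $\Omega$.
\item If $a>0$, then $x\in\Sigma$ and $\alpha x-c=a\nu(x)$. If $b>0$, then
$y\in\Sigma$ and $\beta y-c=b\nu(y)$.
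\item If $a,b>0$ and $Pw=w-\ip we e$, then for all $u\in T_x\Sigma$ and
$v\in T_y\Sigma$
\begin{equation}\label{second}
 \ip{(aA_x-\alpha)u}{u}-\ip{(bA_y-\beta)v}{v}+\frac{z-\eps}{\ell}\,|P(u-v)|^2
 \ge\frac{\eps}{\ell}\,\ip{e}{u-v}^2 .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
The vectors $\alpha x-c$ and $\beta y-c$ are the orthogonal projections of $x-c$
and $y-c$ onto $T_x\M$ and $T_y\M$. If $K=0$, then $\alpha=\beta=1$ and
$a^2-b^2=2\ell z-2\ell(z-\eps)$. If $K\ne0$, then
\[
 \alpha=K\ip cx,\quad \beta=K\ip cy,\quad \ip ce=-\eps,\quad
 a^2+K\alpha^2=|c|^2=b^2+K\beta^2 .
\]
This gives the two identities in (a). Moreover, for $K\neq0$,
$\alpha+\beta=\cs(\dist(p,x))+\cs(\dist(p,y))$, which is bounded below because
$p\in U$ and $z>0$.

Put $\omega(t)=t(z+\eps\log\ell-\eps\log t)$, so that $\omega'(\ell)=z-\eps$ and
$\omega''(\ell)=-\eps/\ell$. The function
\[
 \Psi(x',y')=\tfrac12|x'-p|^2-\tfrac12|y'-p|^2-\omega(|x'-y'|)
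\]
is nonpositive on $\mathcal D$ and vanishes at $(x,y)$. Its gradient in
$\E\times\E$ at that point is $(x-c,\,c-y)$, which proves (b). Its Hessian there
is
\[
 (u,v)\mapsto|u|^2-|v|^2-\frac{z-\eps}{\ell}\,|P(u-v)|^2
 +\frac\eps\ell\,\ip e{u-v}^2 .
\]
Now differentiate $\Psi$ twice along a curve in $\Sigma\times\Sigma$ with
velocity $(u,v)$. By \eqref{acc} and (b), the acceleration adds
\[
 -a\ip{A_xu}u-(1-\alpha)|u|^2+b\ip{A_yv}v+(1-\beta)|v|^2
\]
to the Hessian. The sum is nonpositive, which is \eqref{second}.
\end{proof}

The next lemma replaces Hopf's boundary lemma.

\begin{lemma}\label{attained}
There exists an extremal pair for $p$.
\end{lemma}

\begin{proof}
We have $\zeta\le Z$ and, when $K\le 0$, $\zeta\le-\ell/C$ for large $\ell$.
Hence for $0<\eps\le1$ the function $\zeta+\eps\log\ell$ has a maximum point
$(x,y)$ in $\mathcal D$, and these points stay in a compact subset of
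$\M\times\M$. Comparing with any fixed pair, we see that $z=\zeta(x,y)\to Z$ as
$\eps\to0$. If $\ell$ does not tend to $0$, a subsequence converges to an
extremal pair.

Suppose then that $\ell\to0$. Along a sequence $\eps\to0$ we have
$x,y\to x_0\in\Sigma$ and $e\to e_0$. We use the notation of Lemma
\ref{optimality}; all constants below are independent of $\eps$, and $\eps$ is
small. The numbers $a,b,\alpha,\beta$ are bounded, $\alpha$ and $\beta$ are
bounded below by a positive constant, and $a>b\ge0$. In particular
$x\in\Sigma$. If $b=0$, then $\beta y=\alpha x-a\nu(x)$, so $y=\phi_t(x)$ for a
small $t>0$, contrary to $y\notin\Omega$. Therefore $b>0$, $y\in\Sigma$ and
\begin{equation}\label{normals}
 a\nu(x)-b\nu(y)=\alpha\ell e-K\eps\ell y .
\end{equation}
Since $\Sigma$ is $C^2$, both $\ip{\nu(x)}e$ and $\ip{\nu(y)}e$ are $O(\ell)$.
Taking the product of \eqref{normals} with $e$ we obtain $a\ge1/C$. Lemma
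\ref{optimality}(a) and \eqref{normals} now give
\begin{equation}\label{ab}
 a-b=O(\eps\ell),\qquad \frac{\nu(x)-\nu(y)}{\ell}=\frac\alpha a\,e+O(\eps).
\end{equation}
We may assume $a\to a_0>0$ and $\alpha/a\to k$. Then $e_0$ is a unit vector of
$T_{x_0}\Sigma$ and
\begin{equation}\label{eigen}
 A_{x_0}e_0=k\,e_0 .
\end{equation}

Next we construct an isometry from $T_x\Sigma$ to $T_y\Sigma$. The reflection
$Sw=w-2\ip we e$ maps $T_x\M$ onto $T_y\M$. Applying it to $a\nu(x)=\alpha x-c$,
and using $\ip{x-c}{e}=\eps+\ell/2$, we find
\[
 aS\nu(x)=b\nu(y)-K\eps\ell y-2\eps e .
\]
Hence $S\nu(x)-\nu(y)=O(\eps)$, and $\ip{Sw}{\nu(y)}=-2\eps b^{-1}\ip we$ for
$w\in T_x\Sigma$. Follow $S$ by the reflection along the vector
$S\nu(x)+\nu(y)$, which sends $S\nu(x)$ to $-\nu(y)$. The result is a linear
isometry $R:T_x\Sigma\to T_y\Sigma$ of the form
\[
 Rw=w-2\ip we\,e',\qquad e'=e+O(\eps).
\]
Set $B=R^{-1}A_yR$, $X=aA_x-\alpha$ and $Y=bB-\beta$. We identify the tangent
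spaces near $x_0$ by a continuous orthonormal frame. By \eqref{eigen}, the
reflection along $e_0$ commutes with $A_{x_0}$, so both $A_x$ and $B$ converge to
$A_{x_0}$.

Let $w\in T_x\Sigma$ and $0<\delta\le1$. We apply \eqref{second} with
$u=w-\delta\ell Xw$ and $v=Rw$. Since $u-v=2\ip we e'-\delta\ell Xw$ and
$Pe'=O(\eps)$, we have
\begin{align*}
 \ip{Xu}u&\le\ip{Xw}w-2\delta\ell|Xw|^2+C\delta^2\ell^2|Xw|^2,\\
 |P(u-v)|^2&\le C\delta^2\ell^2|Xw|^2+C\eps^2\ip we^2,\\
 \ip e{u-v}^2&\ge2\ip we^2-C\delta^2\ell^2|Xw|^2,
\end{align*}
with $C$ independent of $\delta$. For a small fixed $\delta$ it follows that
\begin{equation}\label{gain}
 \ip{(X-Y)w}{w}\ge\delta\ell\,|Xw|^2+\frac\eps\ell\,\ip we^2 .
\end{equation}
On the other hand, \eqref{ab} and Lemma \ref{optimality}(a) show that
$X-Y=a(A_x-B)+O(\eps\ell)$. The operator
\[
 L=\int_0^1DF\bigl(B+\theta(A_x-B)\bigr)\,d\theta\ge0
\]
converges to $DF(A_{x_0})$ and satisfies $\tr(L(A_x-B))=F(A_x)-F(B)=0$. Let
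$e^\top$ be the projection of $e$ onto $T_x\Sigma$. Taking the trace of
\eqref{gain} against $L$ yields
\[
 \delta\ell\,\tr(LX^2)+\frac\eps\ell\,\ip{Le^\top}{e^\top}\le C\eps\ell .
\]
Both terms on the left are nonnegative. Thus $\tr(LX^2)=O(\eps)$ and
$\ip{Le^\top}{e^\top}=O(\ell^2)$, and at $x_0$ we obtain
\[
 \textstyle\sum_if_i\,(\kappa_i-k)^2=0,\qquad \ip{DF(A_{x_0})e_0}{e_0}=0 .
\]
The first equation gives $f_i=0$ whenever $\kappa_i\ne k$. The second, with
\eqref{eigen} and \eqref{sym}, gives $f_i=0$ whenever $\kappa_i=k$. This
contradicts \eqref{hyp}.
\end{proof}

\begin{para}\label{geometry}
Let $(x,y)$ be an extremal pair. We apply Lemma \ref{optimality} with $\eps=0$.
Then $\alpha=\beta>0$ and $a=b$, and $a>0$ because $x\neq y$. Hence
$x,y\in\Sigma$ and
\[
 c=p+Ze=\alpha x-a\nu(x)=\alpha y-a\nu(y).
\]
We have $\alpha^2+Ka^2=1-KZ^2$; for $K\ne0$ both sides equal $K|c|^2$. This
number is positive, so there are $r,\rho\in(0,r_K)$ with
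\[
 Z=\sn\rho,\qquad \alpha=\cs\rho\,\cs r,\qquad a=\cs\rho\,\sn r .
\]
With $o=c/\cs\rho$ and $k=\ct r$ we get $e\in T_o\M$ and
\begin{equation}\label{centre}
 \phi_r(x)=\phi_r(y)=o,\qquad p=\cs(\rho)\,o-\sn(\rho)\,e,\qquad
 \nu(x)-\nu(y)=k\ell e .
\end{equation}
Notice that $o$ is determined by $p$ and $e$.

Let $\sigma(x')=x'-2\ip{x'-o}e\,e$ be the reflection of $\M$ in the totally
geodesic hypersurface through $o$ with normal $e$, and let $S$ be its linear
part. Then $\sigma(x)=y$ and $S\nu(x)=\nu(y)$. We denote by $B=SA_yS$ the shape
operator of $\sigma(\Sigma)$ at $x$. We put $v=Sw$ in \eqref{second}, use $PS=P$
and $|P\xi|^2\le|\xi|^2$, and divide by $a$. The result is
\begin{equation}\label{form}
 \ip{(A_x-k)u}u-\ip{(B-k)w}w+\frac{|u-w|^2}{\ell\,\sn r\,\ct\rho}\ge0
 \qquad\text{for $u,w\in T_x\Sigma$.}
\end{equation}
Finally we define
\[
 N=\ker(A_x-B),\qquad V=T_x\Sigma\cap N^\perp,\qquad m=\dim N,\qquad d=n-m .
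\]
\end{para}

\begin{lemma}\label{structure}
For every extremal pair we have $r\in\mathcal R$, $m\ge1$ and
$N=\ker(A_x-k)=\ker(B-k)$. The space $V$ is invariant under $A_x$ and $B$, and
$A_x-B$ is positive definite on $V$. For $0\le\theta\le1$, the operator
$DF(B+\theta(A_x-B))$ is defined and is a positive multiple of the orthogonal
projection onto $N$.
\end{lemma}

\begin{proof}
Taking $u=w$ in \eqref{form} gives $A_x\ge B$. If $u\in N$, then $(u,u)$ is a
zero of the nonnegative quadratic form in \eqref{form}, so it lies in its kernel.
This means $A_xu=Bu=ku$. Hence $V$ is invariant under both operators, and
$A_x>B$ on $V$. The ordered eigenvalues $s_i$ of $B|V$ and $t_i$ of $A_x|V$
therefore satisfy $s_i<t_i$, and those of $(B+\theta(A_x-B))|V$ lie in
$[s_i,t_i]$. The remaining assertions follow from Lemma \ref{box} and \ref{F}.
\end{proof}

\begin{lemma}\label{contact}
Let $(x,y)$ be an extremal pair, let $\M^+=\{x'\in\M:\ip{x'-o}e>0\}$, and let
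$\Lambda$ be the connected component of $\Sigma\cap\sigma(\Sigma)\cap\M^+$
containing $x$. Then $m\le n-1$, and $\Lambda$ is an $m$-dimensional $C^1$
submanifold which is closed in $\M^+$. For each $x'\in\Lambda$ the pair
$(x',\sigma(x'))$ is extremal, with the same $e$, $o$ and $r$, and
$T_{x'}\Lambda=\ker(A_{x'}-k)$.
\end{lemma}

\begin{proof}
The formula defining $\zeta$ gives the value $Z$ on $(x',\sigma(x'))$ for every
$x'\in\M^+$. So this pair is extremal, with the same $e$ and $o$, whenever it
belongs to $\mathcal D$. Since extremal pairs lie in $\Sigma\times\Sigma$, we
deduce that $\overline\Omega\cap\M^+\subseteq\sigma(\overline\Omega)$.

In normal coordinates at $x$, the sets $\Omega$ and $\sigma(\Omega)$ are thus
subgraphs of $C^2$ functions $g_0\le g_1$ defined near $0\in T_x\Sigma$. Both
vanish at $0$ together with their gradients, and $D^2g_0(0)=-A_x$,
$D^2g_1(0)=-B$. In an orthonormal frame, the shape operator of a graph is a
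smooth function of its $2$-jet, affine and order reversing in the Hessian. We
subtract the two equations and integrate along the segment joining the $2$-jets;
by Lemma \ref{structure}, $F$ is defined along it near $0$. We find that
$w=g_1-g_0\ge0$ satisfies
\[
 \tr(\mathsf a\,D^2w)+\mathsf b\cdot Dw+\mathsf c\,w=0 .
\]
The coefficients are continuous, $\mathsf a\ge0$, and
$\mathsf a(0)=\int_0^1DF(B+\theta(A_x-B))\,d\theta$ is positive definite on $N$.

We use coordinates $(\xi,\eta)\in V\times N$. Since $D^2w(0)=A_x-B$, the set
$\{D_\xi w=0\}$ is, near $0$, the graph of a $C^1$ map $\xi=\chi(\eta)$ with
$\chi(0)=0$ and $D\chi(0)=0$. Let $\bar w(\eta)=w(\chi(\eta),\eta)$. Along the
graph we have $D\bar w=D_\eta w$, so $\bar w$ is $C^2$, and
\[
 D^2\bar w=w_{\eta\eta}-w_{\eta\xi}\,w_{\xi\xi}^{-1}\,w_{\xi\eta} .
\]
As $w_{\xi\xi}>0$, completing the square gives $D^2w\ge0\oplus D^2\bar w$ along
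the graph. Consequently
\[
 \tr(\mathsf a_{\eta\eta}D^2\bar w)+\mathsf b_\eta\cdot D\bar w
 -|\mathsf c|\,\bar w\le0,\qquad \bar w\ge0=\bar w(0).
\]
This inequality is uniformly elliptic near $0$, so $\bar w$ vanishes near $0$ by
the strong maximum principle \cite[Theorem 3.5]{GT}. Every zero of $w$ is a
critical point. Hence $\{w=0\}$ coincides near $0$ with the graph of $\chi$.

The same argument applies at each point of $\Sigma\cap\sigma(\Sigma)\cap\M^+$. So
$\Lambda$ is a $C^1$ submanifold of dimension $m$, and its tangent space at each
point is the space $N$ of the corresponding pair. By \eqref{centre} the normal
geodesics of $\Sigma$ along $\Lambda$ pass through $o$. Hence $\dist(\cdot,o)$
has zero differential on $\Lambda$ and equals $r$ there.

If $m=n$, then $\Lambda$ is open and closed in the half of the geodesic sphere
$\{\dist(\cdot,o)=r\}$ that lies in $\M^+$. Then $\Sigma$ contains the whole
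sphere $\overline\Lambda\cup\sigma(\overline\Lambda)$, and equals it by
connectedness. This was excluded.
\end{proof}

\section{Main results}

We keep the notation of Section \ref{sec:pairs} and now let the point $p$ vary.

\begin{lemma}\label{generic}
Suppose $\Sigma$ is a closed solution which is not a geodesic sphere. Then, for
almost every $p\in U$, every extremal pair $(x,y)$ has the following properties.
\begin{enumerate}
\item $V$ is orthogonal to $e$.
\item There is an $(m+1)$-dimensional subspace $\Pi\subseteq T_o\M$ containing
$e$ such that
\[
 \Lambda=\{\cs(r)\,o+\sn(r)\,\theta:\theta\in\Pi,\ |\theta|=1,\ \ip\theta e>0\}.
\]
\item If $\psi_r(x)=e$, then $T_x\Sigma=T_y\Sigma$ and $B=A_y$. Moreover, if
$0\neq\xi\in V$ and $A_x\xi=t\xi$, then $A_y\xi=s\xi$ with
$\Theta_r(s)=-\Theta_r(t)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) For $r\in\mathcal R$, $1\le m\le n-1$, a coordinate projection
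$\pi:\E\to\R^m$ and a rational $q\in\R^m$, consider the $C^1$ map
\[
 \Xi(x,y)=\bigl(\phi_r(x)-\phi_r(y),\ \pi(x)-q\bigr),\qquad x,y\in\Sigma,\ x\ne y .
\]
Let $W$ be the set of zeros of $\Xi$ at which $\dim\ker D\Xi\le n-1$. At each
point of $W$, some $n+1$ components of $\Xi$ have independent differentials. So
$W$ is covered by countably many $C^1$ submanifolds of dimension $n-1$, and
\[
 \Bigl\{\cs(\rho)\,\phi_r(x)-\sn(\rho)\,\frac{x-y}{|x-y|}:(x,y)\in W,\ \rho\in\R\Bigr\}
\]
is $\HM^{n+1}$-null. Let $E_1$ be the union of these countably many null sets.

Suppose $p$ has an extremal pair for which $V$ is not orthogonal to $e$. By Lemma
\ref{contact} the same is true at nearby points of $\Lambda$. Choose $\pi$
injective on $N=T_x\Lambda$. Then $\pi|\Lambda$ is a local diffeomorphism near
$x$, so after moving $x$ slightly in $\Lambda$ we may assume that $q=\pi(x)$ is
rational. Now $\Xi(x,y)=0$. By \eqref{diff}, every $(u,v)\in\ker D\Xi(x,y)$
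satisfies
\[
 \xi:=(A_x-k)u=(A_y-k)v,\qquad \pi(u)=0 .
\]
The vector $\xi$ lies in $V$ and is orthogonal to $\nu(x)-\nu(y)=k\ell e$. It
therefore lies in a space of dimension $d-1$. If $\xi=0$, then $u\in N$, hence
$u=0$, and $v\in S(N)$. Thus $\dim\ker D\Xi\le d-1+m=n-1$, and $p\in E_1$ by
\eqref{centre}.

(b) Let $p\notin E_1$. Write the points of $\Lambda$ as
$\cs(r)\,o+\sn(r)\,\theta$, where $\theta\in T_o\M$ is a unit vector with
$\ip\theta e>0$. The projection of $e$ onto the tangent space of $\Sigma$ at such
a point is $e-\ip e\theta\theta$. By (a) and Lemma \ref{contact} this vector is
tangent to $\Lambda$. The central projection
$\theta\mapsto\theta/\ip\theta e-e$ therefore maps $\Lambda$ onto a closed $C^1$
submanifold of $T_o\M\cap e^\perp$ to which the position vector field is tangent.
Such a submanifold is invariant under dilations. Being closed, it contains the
origin, and so it equals its tangent space at the origin. This proves (b).

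(c) We extend $\nu$, and with it $\phi_r$, to a $C^1$ map on $\E$. For
$r\in\mathcal R$ the $C^1$ map $\phi_r\circ\phi_{2r}-\phi_r$ on $\Sigma$ has zero
differential at $\HM^n$ almost every point of its zero set. Let $G_r$ be the
exceptional set. Then
\[
 E_2=\{\phi_t(x):t\in\R,\ r\in\mathcal R,\ x\in G_r\}
\]
is $\HM^{n+1}$-null. Let $p\notin E_2$ and let $(x,y)$ be an extremal pair with
$\psi_r(x)=e$. Then $y=\phi_{2r}(x)$ and $p=\phi_{r+\rho}(x)$, so $x\notin G_r$.
Also $T_x\Sigma=T_y\Sigma=T_o\M\cap e^\perp$, and $S$ is the identity on this
space. Since $\phi_r(y)=\phi_r(x)$, the chain rule gives
\[
 \bigl(\cs(r)-\sn(r)A_y\bigr)\bigl(\cs(2r)-\sn(2r)A_x\bigr)=\cs(r)-\sn(r)A_x .
\]
We apply this to $\xi$. We have $t\ne k$ and, with $\mu=\Theta_r(t)$,
\[
 \cs(2r)-t\sn(2r)=(\cs r-t\sn r)(\cs r-\mu\sn r).
\]
Hence $(\cs r-\mu\sn r)\bigl(\cs(r)-\sn(r)A_y\bigr)\xi=\xi$, and the assertion
follows from \eqref{theta}.
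\end{proof}

We can now answer \eqref{DE}.

\begin{theorem}\label{main}
Suppose $f$ satisfies \eqref{hyp}. Then the following statements are equivalent.
\begin{enumerate}
\item There is a closed solution in $\M$ which is not a geodesic sphere.
\item There are $d,r,\rho$ as in \eqref{range} such that
$J(\rho,r)^d\times\{\ct r\}^{n-d}\subseteq\{f=0\}$.
\item Some standard torus in $\M$ is a solution.
\end{enumerate}
\end{theorem}

\begin{proof}
By \ref{tori}, (b) implies (c) and (c) implies (a). Assume (a) and choose $p$ as
in Lemma \ref{generic}. Lemma \ref{attained} provides an extremal pair. By Lemma
\ref{generic}(b) and Lemma \ref{contact} we may take $x=\cs(r)\,o+\sn(r)\,e$,
that is, $\psi_r(x)=e$. Then $\ell=2\sn r$. Moreover $1\le d\le n-1$ by Lemmas
\ref{structure} and \ref{contact}.

By Lemma \ref{generic}(c) and Lemma \ref{structure}, $V$ has an orthonormal basis
$\xi_1,\dots,\xi_d$ with
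\[
 A_x\xi_i=t_i\xi_i,\qquad B\xi_i=s_i\xi_i,\qquad s_i<t_i,\qquad
 \mu_i:=\Theta_r(t_i)=-\Theta_r(s_i).
\]
By Lemma \ref{box}, $f$ vanishes on $[s,t]\times\{k\}^{n-d}$ and
$k\notin[s_i,t_i]$. Hence $\Theta_r$ maps $[s_i,t_i]$ increasingly onto
$[-\mu_i,\mu_i]$. Since $\Theta_r$ omits $-\ct r$, we conclude that
$0<\mu_i<\ct r$.

We insert $u=(\cs r+\mu_i\sn r)\xi_i$ and $w=(\cs r-\mu_i\sn r)\xi_i$ in
\eqref{form}. By \eqref{theta},
\[
 \ip{(A_x-k)u}u=-k-\mu_i,\qquad \ip{(B-k)w}w=-k+\mu_i .
\]
So \eqref{form} reads $-2\mu_i+2\mu_i^2/\ct\rho\ge0$, that is,
$\mu_i\ge\ct\rho$. It follows that $r<\rho$. If $K=1$, then
$\cos(r+\rho)=\ip px>0$, so $r+\rho<\pi/2$. Thus \eqref{range} holds and
$J(\rho,r)\subseteq[s_i,t_i]$ for every $i$. This proves (b).
\end{proof}

\begin{corollary}\label{cor}
Suppose $f$ satisfies \eqref{hyp} and one of the following conditions.
\begin{enumerate}
\item $f$ is strictly increasing in each variable.
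\item $\Gamma=\R^n$ and $f$ is real analytic.
\item $f_1>0$ at every zero of $f$ of the form $(0,\dots,0,k,\dots,k)$ with
$k>0$, in which both $0$ and $k$ occur.
\end{enumerate}
Then every closed solution is a geodesic sphere.
\end{corollary}

\begin{proof}
Otherwise $f$ vanishes on the box in Theorem \ref{main}(b). This is incompatible
with (a), and with (c) because $0\in J(\rho,r)$. In case (b) it forces $f$ to
vanish on $\R^d\times\{\ct r\}^{n-d}$, contrary to the conclusion
$k\notin[s_i,t_i]$ of Lemma \ref{box}.
\end{proof}

For surfaces we can also describe the solutions that are not spheres.

\begin{theorem}\label{surfaces}
Suppose $n=2$, $f$ satisfies \eqref{hyp}, and $\Sigma$ is a closed solution which
is not a geodesic sphere. Then $\Sigma$ is the union of the normal circles of a
fixed radius $r$ along a closed regular $C^1$ curve. In particular, $\Sigma$ is a
torus with one constant principal curvature.
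\end{theorem}

\begin{proof}
Given $r\in(0,r_K)$, a \emph{ring} with centre $o\in\M$ and unit axis
$\tau\in T_o\M$ is a circle
\[
 \{\cs(r)\,o+\sn(r)\,\theta:\theta\in T_o\M,\ |\theta|=1,\ \theta\perp\tau\}
\]
which is contained in $\Sigma$ and on which $\phi_r=o$. By Lemmas \ref{attained}
and \ref{generic}(b), almost every $p\in U$ lies in the totally geodesic plane of
a ring $\overline\Lambda\cup\sigma(\overline\Lambda)$ with $r\in\mathcal R$.
Countably many planes have measure zero, so uncountably many rings arise in this
way for a single $r\in\mathcal R$. We fix this $r$ and put $k=\ct r$. The rings
of radius $r$ form a compact family in the Hausdorff distance. Hence the union
$\Sigma_0$ of its non-isolated members is nonempty and closed. We shall prove
that $\Sigma_0$ is open.

Let $I=\{t:(t,k)\in\Gamma,\ f(t,k)=0\}$ and $t_0=\Theta_r^{-1}(0)$. The proof of
Theorem \ref{main} shows that $[t_0-\delta,t_0+\delta]\subseteq I$ for some
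$\delta>0$. By Lemma \ref{box}, $I$ is an interval, $k\notin I$, and
$f_2(t,k)>0$ for $t\in I$. If $f(\lambda,\kappa)=0$ with $\lambda\ge t_0-\delta$,
then $\kappa\le k$. Indeed, otherwise $f$ would vanish on the box between
$(t_0-\delta,k)$ and $(\lambda,\kappa)$, contrary to $f_2(t_0-\delta,k)>0$.
Likewise $\lambda\le t_0+\delta$ implies $\kappa\ge k$. Thus every zero
$(\lambda,\kappa)$ of $f$ satisfies
\begin{equation}\label{sign}
 (k-\kappa)(\lambda-t_0)\ge0,\qquad\text{and}\qquad
 \kappa=k\quad\text{if $|\lambda-t_0|\le\delta$.}
\end{equation}

Let $C$ be a non-isolated ring with centre $o$ and axis $\tau$. By \eqref{diff},
the tangent of $C$ is a principal direction with curvature $k$. The other
principal direction is $\tau$, and its curvature lies in $I$, so it differs from
$k$. Near $C$ the principal curvatures are therefore distinct continuous
functions $\lambda,\kappa$, with $\kappa=k$ on $C$. The $C^1$ function
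$h=\ip{\phi_r-o}\tau$ vanishes on $C$, where $Dh(\tau)=\cs r-\lambda\sn r\ne0$.
So an annular neighbourhood of $C$ is foliated by simple closed level curves of
$h$.

Take rings $C_j\to C$ with $C_j\ne C$ and axes $\tau_j\to\tau$. For large $j$,
$C_j$ is a level curve $\{h=h_j\}$ with $0\ne h_j\to0$. Fix $x\in C$, and let
$x_j\in C_j$ lie on a fixed $C^1$ curve in $\Sigma$ through $x$ with direction
$\tau$. By \eqref{diff},
\[
 \psi_r(x_j)=\psi_r(x)+h_j\,\Theta_r(\lambda(x))\,\tau+o(h_j).
\]
Since $\psi_r(x_j)\perp\tau_j$, we obtain
$\Theta_r(\lambda(x))=-\lim_j\ip{\psi_r(x)}{\tau_j}/h_j$. A pointwise limit of
linear functions is linear. Hence there are an orthonormal basis $e_1,e_2$ of
$T_o\M\cap\tau^\perp$ and a number $\mu\ge0$ such that
\begin{equation}\label{cosine}
 \psi_r=\cos(\vartheta)\,e_1+\sin(\vartheta)\,e_2,\qquad
 \Theta_r(\lambda)=\mu\cos\vartheta\qquad\text{on $C$.}
\end{equation}

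Near $C$ let $v_1,v_2$ be continuous unit principal directions for
$\lambda,\kappa$, and let $u=u_1v_1+u_2v_2$ be a continuous unit tangent field of
the level curves. We choose them so that $v_1=\tau$ and
$u=v_2=-\sin(\vartheta)\,e_1+\cos(\vartheta)\,e_2$ on $C$. The vector
\[
 D\phi_r(u)=\sn(r)\bigl((k-\lambda)u_1v_1+(k-\kappa)u_2v_2\bigr)
\]
is orthogonal to $\tau$. Eliminating $u_1$, we get
\begin{equation}\label{level}
 D\phi_r(u)=(k-\kappa)\,\hat u,\qquad\text{where}\quad
 \hat u=\sn(r)\,u_2\Bigl(v_2-\frac{\ip{v_2}\tau}{\ip{v_1}\tau}\,v_1\Bigr).
\end{equation}
The function $g=\ip{\hat u}{e_2}$ is continuous and equals $\sn(r)\cos\vartheta$
on $C$. Since $\Theta_r$ is increasing on $I$, \eqref{cosine} and compactness
show that $g\,(\lambda-t_0)>0$ at all points near $C$ where
$|\lambda-t_0|\ge\delta$. By \eqref{sign} we conclude that $(k-\kappa)g\ge0$ near
$C$, with equality only where $\kappa=k$. But $(k-\kappa)g$ is the derivative of
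$\ip{\phi_r}{e_2}$ along the closed level curves, so its integral over each of
them is zero. Therefore $\kappa=k$ near $C$.

By \eqref{level}, near $C$ we now have $\phi_r=\gamma\circ h$ for a regular $C^1$
curve $\gamma$. By \eqref{diff}, $\gamma'(h)$ is tangent to $\Sigma$, hence
orthogonal to $\psi_r$. So each level curve is contained in the normal circle of
radius $r$ at the corresponding point of $\gamma$. Being a simple closed curve,
it equals that circle. Thus a neighbourhood of $C$ is foliated by rings, none of
which is isolated. This shows that $\Sigma_0$ is open, so $\Sigma_0=\Sigma$.
Since $\Sigma$ is compact and connected, the local curves $\gamma$ join up to a
closed curve.
\end{proof}

\begin{remark}
Corollary \ref{cor} shows that a closed hypersurface on which $\tr A^q$ is
constant, for an odd integer $q\ge3$, is a geodesic sphere. By Theorem
\ref{main} the same holds if $\sum_i\max\{\kappa_i,0\}^q$ is constant for some
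real $q>1$, although this equation ignores all negative curvatures. In both cases
the constant is a regular value: it is positive, as one sees at a point of
$\Sigma$ farthest from some $p\in U$.
\end{remark}

\begin{remark}\label{dumbbell}
Theorems \ref{main} and \ref{surfaces} fail if $\nabla f$ may vanish at one
point. Non-round rotational examples for relations that degenerate at an umbilic
are discussed in \cite[Section 8]{FM} and \cite{GMT}; here is an explicit
embedded one in $\R^3$. Let $g(1+t)=9t^2$ for $t\ge0$ and $g(1+t)=-t^4$ for
$t\le0$, and let $f=g(\kappa_1)+g(\kappa_2)$. This function is $C^1$, symmetric
and strictly increasing, so no standard torus solves $f=0$. Its gradient vanishes
only at $(1,1)$.

The function $Q(\varrho)=\varrho+3(1-\sqrt\varrho)^2$ satisfies $0<Q<1$ on
$(\frac14,1)$, $Q(\frac14)=Q(1)=1$, $Q'(\frac14)=-2$ and $Q'(1)=1$. So the
equation $(1+\varrho'^2)^{-1/2}=Q(\varrho)$ has a smooth periodic solution
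oscillating between $\frac14$ and $1$. With $w=\varrho^{-1/2}-1$, the surface of
revolution with this profile has principal curvatures $Q/\varrho=1+3w^2$ and
$Q'=1-3w$. It solves $f=0$, and both curvatures equal $1$ where $\varrho=1$.
Closing the piece between two consecutive maxima of $\varrho$ with two unit
hemispheres gives a closed $C^2$ solution shaped like a dumbbell.
\end{remark}

\begin{remark}
For $n\ge3$, Lemma \ref{generic} shows that a closed solution other than a sphere
contains uncountably many round spheres of lower dimension, along each of which
it is tangent to a geodesic sphere. We do not know whether it must be a tube.
Theorem \ref{main} does not depend on this.
\end{remark}

\end{document}
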